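\documentclass[10pt]{amsart}
\usepackage{fullpage, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathfrak{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Unique embeddings into ultrapowers without amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Maps from a separable nuclear C*-algebra into an ultrapower of a $\text{II}_1$ factor are classified by their traces. Among Connes embeddable algebras, such uniqueness forces amenability. We show that in general it does not. We construct a non-amenable group factor $\N=L(\Gamma)$ and prove: (1) every embedding of $\N$ into an ultrapower $\M^\omega$ lifts to a sequence of embeddings into $\M$; (2) if $\M$ is existentially closed, then $\N$ has exactly one embedding into $\M^\omega$ up to unitary equivalence, and traces classify the maps from $\A\otimes C^*(\Gamma)$ for every separable nuclear $\A$. The stability theorem behind these results also shows that (3) there is no enforceable $\text{II}_1$ factor.
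\end{abstract}

\maketitle

\section{Introduction}

Uniqueness theorems for maps into tracial ultrapowers have so far been theorems about amenability. Sherman showed that two unital *-homomorphisms from a separable nuclear C*-algebra into an ultrapower of a $\text{II}_1$ factor are unitarily equivalent once they induce the same trace (\cite[Corollary 3.4]{S}). Jung had proved a converse for the ultrapower of the hyperfinite factor $\RR$ (\cite{J}), and Ozawa later showed that the embeddings of a non-amenable subfactor of $\RR^\omega$ form a nonseparable space modulo unitary equivalence (\cite[Appendix]{B}). Popa asked how large this space is for a general ultraproduct (\cite[Section 2.3]{Po}).

Atkinson and Kunnawalkam Elayavalli answered Popa's question for Connes embeddable domains: the space is nonseparable unless the domain is amenable (\cite{AK}). They also proved that a Connes embeddable algebra must be amenable if it is \textit{self-tracially stable}, meaning that its embeddings into its own ultrapower lift to sequences of endomorphisms. By \cite{MIP}, embeddability is a real restriction. Beyond it, and assuming the continuum hypothesis, \cite{AGK} gives examples of uniqueness up to arbitrary automorphisms of the ultrapower. To our knowledge no non-amenable example of uniqueness up to unitaries has been found; see \cite{Pe} for a recent discussion. Here we give one.

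\smallskip

The letter $\M$ always denotes a $\text{II}_1$ factor, with trace $\tau$ and unitary group $\U(\M)$, and $\omega$ is a free ultrafilter on $\mathbb N$. Embeddings are unital and trace-preserving. Two maps are \textit{weakly approximately unitarily equivalent} if unitary conjugates of one approach the other pointwise in $\|\cdot\|_2$. We view $\M$ as a corner of trace $1$ in $\M_\infty=\M\bar\otimes\mathcal B(\ell^2)$, where 2-norms are computed with the semifinite trace $\Tr$. A \textit{corner} of $\M_\infty$ is cut out by a finite projection. In a group, $[a,b]=aba^{-1}b^{-1}$.

A factor $\M$ is \textit{locally universal} if every separable tracial von Neumann algebra embeds in $\M^\omega$. It is \textit{existentially closed} if trace conditions with parameters in $\M$ which can be solved in a larger tracial algebra can be approximately solved in $\M$. Existentially closed factors are locally universal, and every separable $\text{II}_1$ factor lies in a separable one (\cite{FGHS}). A separable $\M$ has the \textit{Jung property} if all its embeddings into $\M^\omega$ are unitarily equivalent.

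We construct an explicit simple non-amenable group $\Gamma$. With $\N=L(\Gamma)$, we prove the following.

\begin{itemize}
\item For every $\M$, each embedding $\N\to\M^\omega$ lifts to a sequence of embeddings $\N\to\M$ (Theorem \ref{T:lift}). In particular $\N$ is self-tracially stable.
\item Sherman's theorem extends from $\A$ to $\A\otimes C^*(\Gamma)$ exactly when embeddings of $\N$ into each $p\M p$ are weakly approximately unitarily equivalent (Theorem \ref{T:unique}).
\item This holds for every existentially closed $\M$, and then $\N$ has exactly one embedding into $\M^\omega$ up to unitary equivalence (Corollary \ref{T:ec}). So the space in Popa's question can be a point for a non-amenable domain.
\item One cannot replace $\N$ here by $\M$ itself: no locally universal factor has the Jung property. Hence Goldbring's enforceable $\text{II}_1$ factor (\cite{G}), whose existence is listed as open in \cite{Pe}, does not exist (Theorem \ref{T:enf}).
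\end{itemize}

Everything comes from one procedure, which turns an approximate representation of a Steinberg group $G$ into a nearby one with much smaller error. A self-similar coefficient ring lets us fit $k$ commuting copies of $G$ inside $G$ at a cost far smaller than $k$. An averaging argument makes one copy accurate to order $k^{-1/4}$, and that copy is conjugate to a fixed one.

The plan resembles the combination of compression and parallel repetition in \cite{MIP}. Our one deep input is from the same subject: the soundness of the tensor code test (\cite{JNVWY}). Its reading as a stability theorem for abelian 2-groups is due to Chapman, Vidick and Yuen (\cite{CVY}), and our use of a spectral gap follows de la Salle (\cite{dlS}). The averaging argument is related to those of \cite{GH, DOT} for amenable groups and to Monod's use of product measures in bounded cohomology (\cite{Mo}). Theorem \ref{T:lift} implies that $\Gamma$ is not hyperlinear. Such groups were first obtained, by other means, in \cite{ALT}.

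\section{Approximate representations of large powers} \label{S:powers}

A map $v$ from a subset of a group into $\U(\M)$ is \textit{$\eta$-multiplicative} if $\|v(g)v(h)-v(gh)\|_2\le\eta$ whenever $g$, $h$ and $gh$ lie in its domain. Our first lemma says that an approximate representation of $G^k$ can be made very accurate on one coordinate. We write $g_j$ for the element of $G^k$ with $g$ in position $j$ and $e$ elsewhere.

\begin{lemma} \label{T:gain}
Let $B\ni e$ be a finite symmetric subset of a group, put $B'=BB$, and let $v:(B')^k\to\U(\M)$ be $\eta$-multiplicative. Then there are an index $j$, a unitary $V\in\M_\infty$, and a map $\sigma$ from $B$ to the unitary group of a corner of $\M_\infty$, such that
$$\|\sigma(g)\sigma(h)-\sigma(gh)\|_2\le Ck^{-1/4},\qquad \|\sigma(g)-Vv(g_j)V^*\|_2\le C(\eta+k^{-1/4})$$
whenever $g,h,gh\in B$. The constant $C$ depends only on $|B|$.
\end{lemma}

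\begin{proof}
The contractions $\tilde v(x)=\frac12(v(x)+v(x^{-1})^*)$ satisfy $\|\tilde v(x)-v(x)\|_2\le\eta$ and $\tilde v(x^{-1})=\tilde v(x)^*$. Give $B^k$ the uniform measure. For $x,z\in B^k$ define
$$f_{x,z}(y)=\tilde v(x^{-1}y)\tilde v(y^{-1}z),\qquad d_j(x,z)=\sum_{g\in B}\big\|\E(f_{x,z}\mid y_j=g)-\E f_{x,z}\big\|_2^2 .$$
The functions $\E(f\mid y_j)-\E f$ are the projections of $f$ onto mutually orthogonal subspaces, so $\sum_jd_j(x,z)\le|B|$. Fix $j$ with $\E d_j\le|B|/k$.

From now on $x,y,z$ range over $B^{k-1}$, and $(x,g)$ means $x$ with $g$ inserted in position $j$. For $g\in B$ let $K_g\in\M_\infty$ be the matrix with entries $|B|^{1-k}\tilde v(x^{-1}y,g)$. Then $\|K_g\|\le1$, $\|K_g\|_2\le1$ and $K_g^*=K_{g^{-1}}$. Put $K=K_e$. The $(x,z)$ entries of $K_gK_h$ and $KK_{gh}$ are $|B|^{1-k}$ times the conditional expectations of the \textit{same} function $f_{(x,e),(z,gh)}$, given $y_j=g$ and given $y_j=e$. Hence
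\begin{equation} \label{E:key}
\|K_gK_h-KK_{gh}\|_2^2\le 2|B|^2\,\E d_j\le 2|B|^3/k .
\end{equation}

Taking $h=e$ shows that $K$ nearly commutes with $K_g$. We use Connes' device for passing to a spectral projection (\cite{C}). Let $P_t=\chi_{(t,1]}(K)$, and let $\mu$ be the joint spectral measure of left and right multiplication by $K$ at the vector $K_g$. Then
$$\int\|P_tK_g-K_gP_t\|_2^2\,dt=\int|\lambda-\lambda'|\,d\mu\le\|KK_g-K_gK\|_2\le Ck^{-1/2}.$$
So for some $t\in[\frac13,\frac23]$, the projection $P=P_t$ commutes with every $K_g$ up to $Ck^{-1/4}$. The same is true of the inverse $H$ of $PK$ in $P\M_\infty P$, which is $P$ times a fixed Lipschitz function of $K$. Put $\sigma_0(g)=HK_gP$. Up to errors $Ck^{-1/4}$, \eqref{E:key} gives
$$\sigma_0(g)\sigma_0(h)\approx H^2K_gK_hP\approx H^2KK_{gh}P=\sigma_0(gh),\qquad\sigma_0(g)^*\approx\sigma_0(g^{-1}).$$
Also $\sigma_0(e)=P$ and $\|\sigma_0(g)\|\le3$. Polar decomposition in the finite algebra $P\M_\infty P$ now gives a unitary $\sigma(g)$ within $Ck^{-1/4}$ of $\sigma_0(g)$. This proves the first estimate.

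The column with entries $|B|^{(1-k)/2}v(x,e)^*$ is an isometry on the corner $\M$; extend it to a unitary $V$. Multiplicativity of $v$ gives $\|K_g-Vv(g_j)V^*\|_2\le5\eta$. In particular $K$ is within $C\eta$ of the projection $p=V1_\M V^*$. By functional calculus $\|P-K\|_2\le3\|K^2-K\|_2$ and $\|H-P\|_2\le3\|P-K\|_2$. So $P$ and $H$ are within $C\eta$ of $p$, and the second estimate follows.
\end{proof}

To produce maps $v$ with $k$ very large, we will use the vector space $W=(\F_q^2)^{\otimes m}$, where $q$ is a power of $2$. Throughout,
$$\xi=\lambda(1,u_1)\otimes(1,u_2)\otimes\dots\otimes(1,u_m)$$
is the random element obtained from independent uniform $\lambda,u_1,\dots,u_m\in\F_q$. The characters of $W$ are the maps $(-1)^{\operatorname{tr}\varphi(\cdot)}$, with $\varphi$ an $\F_q$-linear functional. Evaluating at $\lambda=1$ identifies $\varphi$ with a polynomial in $u$ of degree at most $1$ in each variable.

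\begin{lemma} \label{T:gap}
Let $q\ge2m$, and let $f,f':W\to\U(\M)$ be $\varepsilon$-multiplicative with $\E\|f(\xi)-f'(\xi)\|_2^2\le\varepsilon^2$. Then $\|f(b)-f'(b)\|_2\le8\varepsilon$ for every $b\in W$.
\end{lemma}

\begin{proof}
Put $F(a)=f(a)^*f'(a)$ and $\Delta(b)^2=\E_a\|F(a+b)-F(a)\|_2^2$. Since $F(a+b)$ is within $2\varepsilon$ of $f(a)^*F(b)f'(a)$, the numbers $\Delta(b)$ and $\|F(b)-1\|_2$ differ by at most $2\varepsilon$. A nonzero polynomial $\varphi$ vanishes with probability at most $m/q$, so $\E|\chi(\xi)-1|^2\ge1$ for each character $\chi\ne1$. By Parseval's identity,
$$\Delta(b)^2\le4\sum_{\chi\ne1}\|\hat F(\chi)\|_2^2\le4\,\E\Delta(\xi)^2\le36\varepsilon^2.\qedhere$$
\end{proof}

The next result is \cite[Theorem 4.1]{JNVWY} for the code of affine functions on $\F_q$. We assume for all lines and pairs what is assumed there only on average. A \textit{partition} is a family of projections with sum $1$.

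\begin{theorem} \label{T:test}
There are absolute constants $C,c>0$ with the following property. Let $m\ge2$. Suppose we are given partitions in $\M$ as follows: $(P^u_a)_{a\in\F_q}$ for $u\in\F_q^m$; $(P^{u,u'}_{a,a'})_{a,a'\in\F_q}$ for $u,u'\in\F_q^m$; and $(P^\ell_g)_g$ for each axis-parallel line $\ell$, indexed by the affine functions $g:\ell\to\F_q$. Suppose that for all $u,u'$ and all $\ell\ni u$ the sums
$$\sum_g\tau(P^\ell_gP^u_{g(u)}),\qquad\sum_{a,a'}\tau(P^{u,u'}_{a,a'}P^u_a),\qquad\sum_{a,a'}\tau(P^{u,u'}_{a,a'}P^{u'}_{a'})$$
are at least $1-\varepsilon$. Then for each integer $\kappa\ge Cm^2$ there is a partition $(P_\varphi)$ in $\M$, indexed by the polynomials of degree at most $1$ in each variable, with
$$\E_u\sum_\varphi\tau(P_\varphi P^u_{\varphi(u)})\ge1-C\kappa^C\big(\varepsilon^c+q^{-c}+e^{-c\kappa/m^2}\big).$$
\end{theorem}

Call $U:(\F_q^2)^m\to\U(\M)$ \textit{$\varepsilon$-multilinear} if it is $\varepsilon$-multiplicative in each variable, if moving a scalar from one variable to another changes it by at most $\varepsilon$, and if any two of its values commute up to $\varepsilon$. Distances are in $\|\cdot\|_2$.

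\begin{proposition} \label{T:multi}
There is an absolute integer $c_0\ge2$ such that the following holds when $m$ is a large power of $2$ and $q=m^{c_0}$. If $U$ is $2^{-\sqrt m/2}$-multilinear, then there is a homomorphism $\rho:W\to\U(\M)$ with
$$\|\rho(w_1\otimes\dots\otimes w_m)-U(w_1,\dots,w_m)\|_2\le m^{-2}\qquad\text{for all }w_1,\dots,w_m.$$
\end{proposition}

\begin{proof}
First, an $\varepsilon$-multiplicative map on $\F_2^\nu$ is uniformly within $C^\nu\varepsilon$ of a homomorphism into $\U(\M)$. Indeed, once the first $\nu-1$ generators have been corrected, average the last one over conjugation by the group they generate and take the sign of the real part. Each such step multiplies the error by a constant. For $\F_q$ and $\F_q^2$ the total loss is polynomial in $m$.

Apply this to the maps $U_u(\lambda)=U(\lambda(1,u_1),(1,u_2),\dots,(1,u_m))$, to the maps $(\lambda,\lambda')\mapsto U_u(\lambda)U_{u'}(\lambda')$, and to the maps obtained from $U((1,u_1),\dots,(1,u_m))$ by letting one variable range over $\F_q^2$. The spectral projections of the resulting homomorphisms are partitions of the three kinds in Theorem \ref{T:test}. For representations $\rho,\rho'$ of a finite abelian group, with spectral projections $P_\chi,P'_\chi$, we have
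$$\E_a\|\rho(a)-\rho'(a)\|_2^2=2-2\sum_\chi\tau(P_\chi P'_\chi).$$
So the hypotheses hold with $\varepsilon=2^{-\sqrt m/2}$. Take $\kappa=m^4$ and $c_0$ large. The same formula shows that $\rho=\sum_\varphi(-1)^{\operatorname{tr}\varphi(\cdot)}P_\varphi$ satisfies
\begin{equation} \label{E:mean}
\E\|\rho(\xi)-U_u(\lambda)\|_2^2\le m^{-8}.
\end{equation}

Now fix $w_1,\dots,w_m$. For $0\le i\le m-2$ the same argument, with the same $q$ and $\kappa$, applies to $U(w_1,\dots,w_i,\cdot)$. It gives a representation $\rho_i$ of $(\F_q^2)^{\otimes(m-i)}$ satisfying the analogue of \eqref{E:mean}, with $\rho_0=\rho$. For $i=m-1$ the first paragraph gives such a $\rho_i$ with a uniform bound.

For a random pair of distinct $t,t'\in\F_q$, write $w_{i+1}=c(1,t)+c'(1,t')$. Let $\xi'$ be an independent copy of $\xi$ in $m-i-1$ variables. A nonzero coefficient $c$ or $c'$ can be absorbed in the uniform scalar of $\xi'$, and a zero coefficient contributes nothing. Thus $\rho_i(w_{i+1}\otimes\xi')$ and $\rho_{i+1}(\xi')$ are both within $Cm^{-4}$ of $U(w_1,\dots,w_{i+1},\xi')$ in root mean square. By Lemma \ref{T:gap}, $\rho_i(w_{i+1}\otimes\cdot)$ is uniformly within $Cm^{-4}$ of $\rho_{i+1}$. Summing over $i$ bounds the error at $(w_1,\dots,w_m)$ by $Cm^{-3}$.
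\end{proof}

\section{Arithmetic in approximate representations} \label{S:arith}

The Leavitt algebra $\LL$ is the $\F_2$-algebra generated by $s_0,s_1,t_0,t_1$ with relations $t_as_b=\delta_{ab}$ and $s_0t_0+s_1t_1=1$. It is simple with center $\F_2$ (\cite{L}). Fix a nonzero finitely presented $\F_2$-algebra $D$ containing $\LL$ unitally. Let Thompson's group $F$ act on the set $\Omega$ of dyadic rationals in $(0,1)$, and form the algebraic crossed product
$$R=D^{\otimes\Omega}\rtimes F .$$
This is a ring analogue of the twisted Brin--Thompson groups of \cite{BZ}. We identify $D$ with the tensor factor at $\frac12$.

The algebra $R$ is finitely presented. Indeed $F$ is finitely presented, it is transitive on the two-element subsets of $\Omega$, and the stabilizer of $\frac12$ is finitely generated (\cite{CFP}). So it suffices to add, to presentations of $D$ and $\F_2[F]$, the relations that $D$ commutes with this stabilizer and with one conjugate of $D$ at another point. Fix a finite presentation of $R$, with generating set $Y\ni1$.

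The maps $x\mapsto(1+x)/4$ and $x\mapsto(2+x)/4$ induce injective unital endomorphisms $\Phi_0,\Phi_1$ of $R$ with commuting ranges. Put $\Phi=\Phi_0$. If $\gamma\in F$ agrees with the first map on $[\frac14,\frac12]$, then
\begin{equation} \label{E:idem}
\Phi^2=\Ad\gamma\circ\Phi .
\end{equation}

The Steinberg group $\St_n(R)$ has generators $x_{ij}(r)$, for $r\in R$ and distinct $i,j\le n$. Its relations are $x_{ij}(r)x_{ij}(r')=x_{ij}(r+r')$, $[x_{ij}(r),x_{jl}(r')]=x_{il}(rr')$ for $i\ne l$, and $[x_{ij}(r),x_{kl}(r')]=1$ for $j\ne k$, $i\ne l$. It maps onto the group $E_n(R)$ generated by the elementary matrices. It is finitely presented for $n\ge4$ (\cite{KM}); we need a quantitative form of this, and we take $n\ge5$.

A \textit{system} in a group is a family $X=(X_{ij})$ indexed by the distinct pairs $i,j\le n$. Define
$$(X+X')_{ij}=X_{ij}X'_{ij},\qquad(XX')_{ij}=[X_{il},X'_{lj}],$$
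where $l$ is the least index other than $i,j$. A set of systems with a distinguished member $I$ is \textit{admissible} if all its members $X,X'$ satisfy
\begin{equation} \label{E:adm}
X_{ij}^2=1,\qquad[X_{ij},X'_{kl}]=1\ \ (j\ne k,\ i\ne l),\qquad[X_{ij},I_{jl}]=X_{il}=[I_{ij},X_{jl}]\ \ (i\ne l).
\end{equation}

\begin{lemma} \label{T:sys}
An admissible set remains admissible when all sums and products of two members are adjoined. The product does not depend on the choice of middle index, and the operations satisfy the axioms of a ring of characteristic $2$ with unit $I$.
\end{lemma}

\begin{proof}
We use the identity $[ab,c]=a[b,c]a^{-1}[a,c]$ and the following consequence. If $[a,c]=1$, and $[b,c]$ commutes with $[a,b]$ and $c$, then
\begin{equation} \label{E:hw}
[[a,b],c]=[a,[b,c]].
\end{equation}
To see this, expand $a[b,c]a^{-1}=[[a,b]b,c]$. For distinct $i,j,k,l$, applying \eqref{E:hw} to $X_{ij},I_{jk},X'_{kl}$ gives $[X_{ik},X'_{kl}]=[X_{ij},X'_{jl}]$. So the middle index is immaterial.

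The second relation in \eqref{E:adm} clearly passes to sums. It passes to products, in one argument at a time, because we may choose the middle index outside $\{i,j,k,l\}$. Now \eqref{E:hw} applies to any $X_{ij},X'_{jk},X''_{kl}$. This gives associativity, and the third relation for products. The identity for $[ab,c]$ and its mirror image give the distributive laws, and the third relation for sums. The first relation follows from commutativity for sums and from distributivity for products.
\end{proof}

A \textit{formula} is a bracketed expression in the elements of $Y$ using sums and products, with $0$ standing for $1+1$. Its \textit{depth} is that of its binary tree. A \textit{move} rewrites one subformula by an axiom of unital rings of characteristic $2$ or by a defining relation of $R$. Two formulas have the same value in $R$ exactly when they are connected by moves.

Given systems $X(y)$ in $\U(\M)$ for $y\in Y$, with $I=X(1)$, each formula $f$ defines a system $X(f)$. We call $X$ a \textit{$\delta$-representation of rank $n$} if, up to $\delta$ in $\|\cdot\|_2$, the systems $X(y)$ satisfy \eqref{E:adm} and $X(f)=X(g)$ for each defining relation $f=g$ of $R$. By Lemma \ref{T:sys}, the exact versions of these finitely many relations present $\St_n(R)$.

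Each conclusion of Lemma \ref{T:sys} uses boundedly many instances of \eqref{E:adm}, and the operations on systems are 4-Lipschitz. Induction on depth therefore gives a constant $C$ such that, in any $\delta$-representation and for $d\ge1$:
\begin{equation} \label{E:cost}
\parbox{0.85\textwidth}{formulas of depth at most $d$ satisfy the Steinberg relations up to $C^d\delta$, and a move between two such formulas changes $X(f)$ by at most $C^d\delta$.}
\end{equation}

Let $m$ be a large power of $2$ and $q=m^{c_0}$. Call a formula \textit{short} if its depth is $(\log m)^{O(1)}$. Write $f\equiv g$ if $f$ and $g$ are connected by $\exp((\log m)^{O(1)})$ moves through short formulas. The implied constants will be uniform over each family of formulas under discussion. By \eqref{E:cost}, if $\delta\le2^{-\sqrt m}$ and $m$ is large, then Steinberg relations among short formulas, and equalities $X(f)=X(g)$ with $f\equiv g$, hold up to $2^{-2\sqrt m/3}$.

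Choose formulas for the elements $\Phi_b(y)$, with $\Phi_b(1)=1$, so that $\Phi_b$ acts on formulas by substitution. Give $\F_q^2$ the coordinatewise product, with minimal idempotents $\epsilon_0,\epsilon_1$. For $h\in\{0,1\}^m$ put $\epsilon_h=(\epsilon_{h_1},\dots,\epsilon_{h_m})$.

\begin{lemma} \label{T:short}
Fix a finite set $E\subset R$ containing $Y$, and a formula for each of its elements. There are short formulas $\langle r,w\rangle$, for $r\in E$ and $w\in(\F_q^2)^m$, with the following properties.
\begin{enumerate}
\item Up to $\equiv$, $\langle r,w\rangle$ is additive in each $w_i$ and unchanged when a scalar is moved from one $w_i$ to another.
\item $\langle r,w\rangle+\langle r',w\rangle\equiv\langle r+r',w\rangle$ if $r+r'\in E$, and $\langle r,w\rangle\langle r',w'\rangle\equiv\langle rr',ww'\rangle$ if $rr'\in E$.
\item For each $h$ there are short $S,T$ with $TS\equiv1$ and $\langle r,\epsilon_h\rangle\equiv S\Phi(r)T$ for all $r\in E$.
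\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, identities and commutation are meant in the sense of $\equiv$. A substitution $\Phi_b$ adds at most a constant to depths and turns a move into boundedly many moves. So for a binary word $\alpha$ of length $O(\log m)$, the composite $\Phi_\alpha$ preserves shortness and $\equiv$.

If $f$ commutes with $g$ and $g'$, a few further moves make it commute with $g+g'$ and $gg'$. Start from the finitely many identities $\Phi_0(y)\Phi_1(y')=\Phi_1(y')\Phi_0(y)$ and work up the trees. This shows that $\Phi_0(f)$ commutes with $\Phi_1(g)$ for all short $f,g$. Hence $\Phi_\alpha(f)$ commutes with $\Phi_\beta(g)$ whenever $\alpha,\beta$ have length $O(\log m)$ and neither is a prefix of the other.

Write $q=2^\nu$, so $\nu=O(\log m)$. The words $s_0,s_1s_0,\dots,s_1^{\nu-2}s_0,s_1^{\nu-1}$ and their reversals in $t_0,t_1$ give $\nu\times\nu$ matrix units in $\LL$. Thus $\F_q\subset\mathbb M_\nu(\F_2)\subset\LL$. Each field element has a formula of size polynomial in $\nu$, and the addition and multiplication tables are verified by multiplying out, in polynomially many moves. Let $\bar\lambda$ be the image under $\Phi_{11}$ of the formula for $\lambda$.

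Index $i=1,\dots,m$ by the binary words $\alpha$ of length $\log_2m$, and let $s_{i,b},t_{i,b}$ be the images of $s_b,t_b$ under $\Phi_{10\alpha}$. For $z=(z_0,z_1)\in\F_q^2$ put
$$[z]_i=\bar z_0\,s_{i,0}t_{i,0}+\bar z_1\,s_{i,1}t_{i,1}.$$
The map $z\mapsto[z]_i$ is $\F_q$-linear and multiplicative. Its values commute with the $\bar\lambda$, with every $[z']_{i'}$, and with $\Phi(r)$. Define
$$\langle r,w\rangle=\Phi(r)\prod_{i=1}^m[w_i]_i,$$
with the product bracketed along the complete binary tree.

For (1), carry a sum or a scalar along the path from a leaf to the root. The first part of (2) is distributivity. For the second, apply at each node the interchange $(ab)(a'b')\equiv(aa')(bb')$, valid when $b$ commutes with $a'$. The same interchange gives (3), with $S=\prod_is_{i,h_i}$ and $T=\prod_it_{i,h_i}$.
\end{proof}

Finally we record a conjugation. For $i\le n$ put $i'=i+n$. Suppose $ts=1$, and let $c(s,t)=\prod_{i\le n}x_{ii'}(s)x_{i'i}(t)x_{ii'}(s)$ in $\St_{2n}(R)$. The $i$th factor has matrix $\left(\begin{smallmatrix}1+st&s\\t&0\end{smallmatrix}\right)$, an involution. By the Steinberg relations it acts through this matrix on the generators in any row or column other than $i,i'$. So conjugation by $c(s,t)$ sends $x_{i'j'}(r)$ to $x_{ij}(srt)$, and conjugation by $c(1,1)$ sends $x_{ij}(r)$ to $x_{i'j'}(r)$. With $u=c(s,t)c(1,1)$ we get
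\begin{equation} \label{E:conj}
u\,x_{ij}(r)\,u^{-1}=x_{ij}(srt)\qquad(i,j\le n,\ r\in R).
\end{equation}
The derivation uses a fixed number of Steinberg relations, ring axioms, and instances of $ts=1$. By \eqref{E:cost}, it remains valid up to $2^{-\sqrt m/2}$ in a $2^{-\sqrt m}$-representation of rank $2n$, for short formulas with $ts\equiv1$.

\section{Stability for Steinberg groups} \label{S:stab}

Fix $n\ge5$. Constants in this section depend only on $n$ and the choices made for $R$.

\begin{proposition} \label{T:step}
Let $m$ be a sufficiently large power of $2$, and let $X$ be a $2^{-\sqrt m}$-representation of rank $2n$ in $\M$. Then there are a $2^{-\sqrt{2m}}$-representation $X'$ of rank $2n$ in a corner of $\M_\infty$, and a unitary $V\in\M_\infty$, such that
$$\|X'_{ij}(y)-VX_{ij}(\Phi(y))V^*\|_2\le1/m\qquad(i,j\le n,\ y\in Y).$$
\end{proposition}

\begin{proof}
Let $E$ consist of $Y$, the products of two elements of $Y$, and the values of all subformulas of the defining relations of $R$. We write $\approx$ for equality up to $Cm^{-2}$. By Lemma \ref{T:short}(1), each map $w\mapsto X_{ij}(\langle r,w\rangle)$ is $2^{-\sqrt m/2}$-multilinear. Proposition \ref{T:multi} gives representations $\rho^r_{ij}$ of $W$ with
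\begin{equation} \label{E:near}
\rho^r_{ij}(w_1\otimes\dots\otimes w_m)\approx X_{ij}(\langle r,w\rangle).
\end{equation}

We claim that for \textit{all} $a,b$ in the algebra $W$, whenever the superscripts lie in $E$,
\begin{align}
[\rho^r_{ij}(a),\rho^{r'}_{kl}(b)]&\approx1&&(j\ne k,\ i\ne l),\label{E:s1}\\
\rho^r_{ij}(a)\rho^{r'}_{ij}(a)&\approx\rho^{r+r'}_{ij}(a),\label{E:s2}\\
[\rho^r_{ij}(a),\rho^{r'}_{jl}(b)]&\approx\rho^{rr'}_{il}(ab)&&(i\ne l).\label{E:s3}
\end{align}
For elementary tensors these follow from \eqref{E:near} and Lemma \ref{T:short}(2). We extend them with Lemma \ref{T:gap}.

For \eqref{E:s1}, fix an elementary $a$ and compare the representation $\rho^{r'}_{kl}$ with its conjugate by $\rho^r_{ij}(a)$. This gives all $b$; then fix $b$ and exchange the roles. Both sides of \eqref{E:s2} are now approximately multiplicative in $a$, so the lemma applies to them. For \eqref{E:s3}, omit the superscripts. First fix an elementary $a$ and compare, as functions of $b$,
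$$\rho_{ij}(a)\rho_{jl}(b)\rho_{ij}(a)\quad\text{and}\quad\rho_{il}(ab)\rho_{jl}(b).$$
Then fix any $b$ and compare, as functions of $a$,
$$\rho_{jl}(b)\rho_{ij}(a)\rho_{jl}(b)\quad\text{and}\quad\rho_{ij}(a)\rho_{il}(ab).$$
All four functions are approximately multiplicative by \eqref{E:s1}. This proves the claim.

Put $k=2^m$, and identify the algebra $W$ with $\F_q^k$ using the idempotents $\epsilon_{h_1}\otimes\dots\otimes\epsilon_{h_m}$. For a generator $s=x_{ij}(y)$ of $G=\St_{2n}(R)$ and a set $J$ of coordinates, let $s[J]=\rho^y_{ij}(1_J)$. Extend this notation to words in the generators. By \eqref{E:s1}--\eqref{E:s3} and the choice of $E$, the $s[J]$ approximately satisfy our presentation of $G$.

If $J\cap J'=\emptyset$, then $s[J\cup J']=s[J]s[J']$ exactly. Moreover $s[J]$ approximately commutes with $s'[J']$ for every generator $s'$. This follows directly from \eqref{E:s1} and \eqref{E:s3} unless the index pairs are $ij$ and $ji$. In that case use $\rho^{y'}_{ji}(1_{J'})\approx[\rho^{y'}_{jl}(1_{J'}),\rho^1_{li}(1_{J'})]$. Thus any $p$ disjoint sets approximately satisfy the obvious finite presentation of $G^p$.

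Let $B\subset G$ be a finite symmetric set containing $e$, the generators, and all initial segments of the relators. Choose a word $\bar g$ for each $g\in B'=BB$. For $x\in(B')^k$ define, in a fixed order,
$$v(x)=\prod_{g\in B'}\bar g[\{h:x_h=g\}].$$
Suppose $x,x',xx'\in(B')^k$. Partition the coordinates by the value $(g,g')$ of $(x_h,x'_h)$. Then $v(x)v(x')v(xx')^*$ is the evaluation, on these sets, of one fixed word in the generators of a fixed power of $G$. The word is trivial, since its $(g,g')$ component is $gg'(gg')^{-1}$. So $v$ is $Cm^{-2}$-multiplicative.

Apply Lemma \ref{T:gain}, obtaining a coordinate $h$ and a map $\sigma$, and put $X'_{ij}(y)=\sigma(x_{ij}(y))$. Its corner has trace close to $1$, and it satisfies the relators up to $C2^{-m/4}\le2^{-\sqrt{2m}}$. Up to $Cm^{-2}$ and a single unitary conjugation, $X'_{ij}(y)$ equals
$$v(x_{ij}(y)_h)\approx X_{ij}(\langle y,\epsilon_h\rangle)\approx X_{ij}(S\Phi(y)T),$$
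by \eqref{E:near} and Lemma \ref{T:short}(3). For $i,j\le n$, a further conjugation \eqref{E:conj} removes $S$ and $T$.
\end{proof}

\begin{theorem} \label{T:stab}
For each $\varepsilon>0$ there is $\delta>0$ with the following property. If $X$ is a $\delta$-representation of rank $2n$ in any $\text{II}_1$ factor $\M$, then there is a homomorphism $\sigma$ from $\St_n(R)$ to the unitary group of a corner of $\M_\infty$ with
$$\|\sigma(x_{ij}(y))-X_{ij}(\Phi(y))\|_2\le\varepsilon\qquad(i,j\le n,\ y\in Y).$$
\end{theorem}

\begin{proof}
Take a large power $m$ of $2$, and put $m_\nu=2^\nu m$ and $\delta=2^{-\sqrt m}$. Starting from $X^0=X$, Proposition \ref{T:step} gives $2^{-\sqrt{m_\nu}}$-representations $X^\nu$ in corners $P_\nu\M_\infty P_\nu$. Since $\Tr(P_{\nu+1})/\Tr(P_\nu)=1+O(1/m_\nu)$, all these traces lie in $[\frac12,2]$, and we may ignore normalizations.

Let $Z^\nu$ be the tuple $(X^\nu_{ij}(\Phi(y)))_{i,j\le n,\,y\in Y}$. Its entries are fixed words in the $X^\nu_{ij}(y)$ with $i,j\le n$. So $Z^{\nu+1}$ is within $C/m_\nu$ of a unitary conjugate of $(X^\nu_{ij}(\Phi^2(y)))$. By \eqref{E:idem} and \eqref{E:conj}, the latter is within $C/m_\nu$ of a unitary conjugate of $Z^\nu$. After conjugating each $X^{\nu+1}$ in turn, we have $\|Z^{\nu+1}-Z^\nu\|_2\le C/m_\nu$ entrywise.

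Thus $Z^\nu$ converges in $\|\cdot\|_2$ to a tuple within $2C/m$ of $Z^0$. It consists of unitaries in the corner given by $\lim P_\nu$. By \eqref{E:cost}, $Z^\nu$ is a $C2^{-\sqrt{m_\nu}}$-representation of rank $n$. So the limit satisfies the presentation of $\St_n(R)$ exactly.
\end{proof}

\section{Uniqueness for maps into ultrapowers} \label{S:unique}

In this section $D=\LL$. An element of $R$ is \textit{supported in} an interval if it involves only tensor factors and elements of $F$ supported there. Let $R'\subset R$ be the unital subalgebra of elements supported in compact subintervals of $(0,1)$. Any finite subset of $R'$ commutes with a copy of $\LL$ in $R'$. Define
$$\Gamma=\bigcup_nE_n(R'),\qquad\N=L(\Gamma).$$

\begin{lemma} \label{T:char}
The group $\Gamma$ is simple and non-amenable, and $\N$ is a $\text{II}_1$ factor. Every homomorphism $\Gamma\to\U(\M)$ is the direct sum of a trivial representation and one which extends to an embedding of $\N$ into some $p\M p$. Either summand may be absent.
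\end{lemma}

\begin{proof}
We first check that $R'$ is simple. In a nonzero ideal choose $\sum_\gamma a_\gamma\gamma\ne0$ with the fewest terms. Since $\LL^{\otimes\Omega}$ is simple, we may assume $a_e=1$. By minimality this element commutes with $\LL^{\otimes\Omega}$, so $ba_\gamma=a_\gamma\gamma(b)$ for all $b$ in that algebra. If $\gamma\ne e$, take $b=s_0t_0$ at a point $x\ne\gamma(x)$ such that $a_\gamma$ involves neither $x$ nor $\gamma(x)$. This forces $a_\gamma=0$. So the ideal contains $1$.

Suppose a normal subgroup contains $g\in E_d(R')$, with $r=(g-1)_{li}\ne0$. Then it contains the elementary matrix $[x_{d+2,l}(1),[g,x_{i,d+1}(1)]]=x_{d+2,d+1}(r)$. By the Steinberg relations and simplicity of $R'$, it is all of $\Gamma$. So $\Gamma$ is infinite and simple, hence ICC. It is non-amenable because it contains $E_3(\LL)$, an infinite group with property (T) (\cite{EJ}).

Let $g\in E_d(R')$, and take $s_b,t_b$ from a copy of $\LL$ commuting with its entries. The block row $S=(s_0\ \ s_1)$ and the corresponding block column $T$ satisfy $TS=1$ and $S((g-1)\oplus(g-1))T=g-1$. So $\left(\begin{smallmatrix}1+ST&S\\T&0\end{smallmatrix}\right)\in E_{3d}(R')$ conjugates $1\oplus g\oplus g$ to $g$. Let $g^{(j)}$ be the copy of $g$ in the $j$th diagonal block. As $\Gamma$ contains the permutation matrices, $g^{(j)}$ and $gg^{(j)}$ are conjugate to $g$ for $j\ge2$.

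Let $\chi$ be an extreme trace on $\Gamma$. The sequence $g^{(j)}$ eventually commutes with each group element, so it tends weakly to the scalar $\chi(g)$ in the factor representation of $\chi$. Hence $\chi(g)=\lim\chi(gg^{(j)})=\chi(g)^2$. Thus $\chi$ is the indicator function of a normal subgroup, and equals $1$ or $\delta_e$. Every trace on $\Gamma$ is therefore a convex combination of these two. For a given representation, the trace on the complement of the invariant vectors must be a multiple of $\delta_e$. This gives the last assertion.
\end{proof}

\begin{lemma} \label{T:k2}
For $d\ge3$, the homomorphism $\St_d(R)\to\St_{2d}(R)$ induced by $\Phi$ factors through $E_d(R)$.
\end{lemma}

\begin{proof}
Let $z\in\St_d(R)$ have trivial matrix. Then $\Phi(z)$ commutes with the generators in the last row and column, as in \cite[Theorem 5.1]{Mi}, so it is central. Take $s_b,t_b\in\Phi_1(\LL)$, and let $\theta_b$ be the homomorphism induced by $r\mapsto s_b\Phi(r)t_b$. The ranges of $\theta_0$ and $\theta_1$ commute, because their coefficients annihilate each other. (For index pairs $ij$ and $ji$, write one generator as a commutator.) So $\Phi(z)=\theta_0(z)\theta_1(z)$. By \eqref{E:conj} each $\theta_b(z)$ is conjugate to $\Phi(z)$, hence equal to it. Thus $\Phi(z)=\Phi(z)^2$.
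\end{proof}

\begin{theorem} \label{T:lift}
Let $\M$ be any $\text{II}_1$ factor and $\pi:\N\to\M^\omega$ an embedding. Then there are embeddings $\pi_j:\N\to\M$ with $\pi(x)=(\pi_j(x))$ for all $x\in\N$.
\end{theorem}

\begin{proof}
Choose unitary representatives $\pi(g)=(u_j(g))$ for $g\in\Gamma$. Fix a finite set $\Sigma\subset\Gamma$ containing some $g\ne e$. By diagonalization, it is enough to find, for $\omega$-almost all $j$, an embedding $\N\to\M$ within any prescribed tolerance of $u_j$ on $\Sigma$.

Choose $d\ge3$ and a closed interval $J\subset(0,1)$ with dyadic endpoints, such that the elements of $\Sigma$ are products of elementary matrices of size $d-1$ with entries supported in $J$. We need two auxiliary maps.

First, choose $\gamma\in F$ such that $\Ad\gamma\circ\Phi^3$ fixes the elements supported in $J$. Put $\alpha=\Ad\gamma\circ\Phi:R\to R'$.

Second, let $S$ be the $d\times\infty$ matrix with the identity in its first $d-1$ rows and columns, and with $s_0,s_1s_0,s_1^2s_0,\dots$ in the remaining columns of its last row. Build the $\infty\times d$ matrix $T$ in the same way from $t_0,t_0t_1,t_0t_1^2,\dots$. Then $TS=1$, so $\beta(g)=1+S(g-1)T$ is an injective homomorphism fixing $E_{d-1}(R')$. The $x_{il}(r)$ with $\min(i,l)<d$ generate $\Gamma$ and are sent to elementary matrices. Thus $\beta(\Gamma)\subset E_d(R')$.

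Put $n=2d$. Given $\delta>0$, the unitaries $u_j(\alpha(x_{il}(y)))$ form a $\delta$-representation of rank $2n$ for $\omega$-almost all $j$. Theorem \ref{T:stab} gives a representation $\sigma$ of $\St_n(R)$ close to $u_j\circ\alpha\circ\Phi$ on the generators. By Lemma \ref{T:k2}, $\sigma\circ\Phi\circ\beta$ is a well-defined representation of $\Gamma$. The elements of $\Sigma$ are represented by fixed words and are fixed by $\alpha\Phi^2\beta$. So this representation is as close to $u_j$ on $\Sigma$ as we like.

Since $\tau(u_j(g))\to0$ along $\omega$ for $g\ne e$, its trivial summand has small trace. Discard that summand. By Lemma \ref{T:char} we obtain an embedding $\theta:\N\to P\M_\infty P$ close to $u_j$ on $\Sigma$, and then $\|P-1_\M\|_2$ is small.

It remains to correct $P$. Replacing $\theta$ by $\theta\circ\beta$ does not change it on $\Sigma$. It makes the relative commutant diffuse, as $\beta(\Gamma)$ commutes with the infinite group $x_{d+1,d+2}(R')$. If $\Tr(P)>1$, cut down by a projection of trace $1$ in this commutant. If $\Tr(P)<1$, add an orthogonal copy of a cut-down of trace $1-\Tr(P)$. Finally, conjugate by a partial isometry from the new $P$ to $1_\M$ which is close to $P$ in $\|\cdot\|_2$.
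\end{proof}

In particular $\N$ embeds in $\M^\omega$ only if it embeds in $\M$. So $\N$ does not embed in $\RR^\omega$, in agreement with \cite{J, AK}.

\begin{theorem} \label{T:unique}
The following conditions on a $\text{II}_1$ factor $\M$ are equivalent.
\begin{enumerate}
\item For every separable unital nuclear C*-algebra $\A$, any two unital *-homomorphisms $\pi,\rho:\A\otimes C^*(\Gamma)\to\M^\omega$ with $\tau\circ\pi=\tau\circ\rho$ are unitarily equivalent.
\item For every nonzero projection $p\in\M$, any two embeddings $\N\to p\M p$ are weakly approximately unitarily equivalent.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) $\Rightarrow$ (2): Given embeddings $\theta,\theta'$, apply (1) with $\A=\C$ to $g\mapsto\theta(g)+1-p$ and $g\mapsto\theta'(g)+1-p$. The resulting unitary commutes with $p$. Representatives of its compression to $(p\M p)^\omega$ give the approximate equivalence.

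(2) $\Rightarrow$ (1): Any two embeddings $\N\to(p\M p)^\omega$ are unitarily equivalent. Indeed, lift both by Theorem \ref{T:lift}, and use (2) to conjugate the $j$th lifts to within $1/j$ on the first $j$ elements of $\Gamma$.

Now $\pi$ and $\rho$ extend to embeddings of the von Neumann algebra $\Q$ generated by the GNS representation of their common trace. The image of $\A$ generates a hyperfinite algebra (\cite{C}). By Lemma \ref{T:char} and factoriality of $\N$, we have $\Q=\Q_0\oplus(\Q_1\bar\otimes\N)$ with $\Q_0,\Q_1$ hyperfinite.

Let $\mathcal F_i\subset\Q_i$ be finite-dimensional unital subalgebras. After conjugating, we may assume that $\pi$ and $\rho$ agree on $\mathcal F_0\oplus\mathcal F_1$ and map it into $\M$. For each matrix block of $\mathcal F_1$, with matrix units $e_{ab}$, we get two embeddings of $\N$ into $e_{11}\M^\omega e_{11}$. If $u$ conjugates them, then $\sum_ae_{a1}ue_{1a}$ conjugates $\pi$ to $\rho$ on that block tensored with $\N$. So $\pi$ and $\rho$ are unitarily equivalent on $\mathcal F_0\oplus(\mathcal F_1\otimes\N)$.

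These subalgebras approximate any finite subset of $\Q$, so $\pi$ and $\rho$ are weakly approximately unitarily equivalent. For maps from a separable C*-algebra into $\M^\omega$, this implies unitary equivalence (\cite[Theorem 3.1]{S}).
\end{proof}

\begin{corollary} \label{T:ec}
Let $\M$ be existentially closed. Then $\M$ contains $\N$ and satisfies the conditions of Theorem \ref{T:unique}. Hence $\N$ has exactly one embedding into $\M^\omega$ up to unitary equivalence, and every automorphism of $\M^\omega$ agrees with an inner automorphism on any given copy of $\N$.
\end{corollary}

\begin{proof}
Local universality and Theorem \ref{T:lift} give $\N\subset\M$. Let $\theta,\theta':\N\to p\M p$ be embeddings. A tracial HNN extension of $\M$ (\cite{FV}) contains a unitary which commutes with $p$ and conjugates $\theta$ to $\theta'$. So $\M$ contains unitaries which do this approximately. Compressing them by $p$ and taking unitary parts gives (2).
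\end{proof}

\section{A limitation from logic} \label{S:logic}

It is natural to ask whether the domain in Corollary \ref{T:ec} can be enlarged to all of $\M$. The obstruction is computability. Its model is the fact that isolated points in the space of marked groups have solvable word problem and are not dense (\cite{CGP}).

\begin{theorem} \label{T:enf}
No separable locally universal $\text{II}_1$ factor has the Jung property. Consequently there is no enforceable $\text{II}_1$ factor.
\end{theorem}

\begin{proof}
An enforceable factor would be separable and locally universal and would have the Jung property (\cite{G}; see also \cite[Introduction]{Pe}). So suppose that $\M$ has these three properties.

Choose disjoint recursively enumerable sets $A_0,A_1\subset\mathbb N$ which no recursive set separates. Consider the abelian group generated by $g,g_1,g_2,\dots$, with relations $g_\ell=e$ for $\ell\in A_0$ and $g_\ell=g$ for $\ell\in A_1$. In it $g\ne e$. By Higman's theorem (\cite{H}) it embeds in a finitely presented group $\Lambda$, with the $g_\ell$ given by computable words. Form $R$ from $D=\LL\otimes\F_2[\Lambda]$. The group $G=\St_5(R)$ is finitely presented and has property (T) (\cite{EJ}). Put $z=x_{12}(g+1)$ and $z_\ell=x_{12}(g_\ell+1)$. Then $z_\ell=e$ for $\ell\in A_0$, and $z_\ell=z$ for $\ell\in A_1$.

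There is a homomorphism $\sigma:G\to\U(\M)$ with $\sigma(z)\ne1$. To find it, let $p\in\M$ have trace $\frac12$. By local universality $L(\St_{10}(R))$ embeds in $(p\M p)^\omega$. As $\Phi(z)\ne e$, Theorem \ref{T:stab} gives a representation of $G$ which is nontrivial on $z$ and lives in a corner equivalent to a subprojection of $1_\M$. Add a trivial summand. Now fix a rational $c$ and $\kappa>0$ with $\operatorname{Re}\tau(\sigma(z))\le c<1-2\kappa$.

By property (T) there is $\varepsilon>0$ such that any two representations of $G$ in a tracial algebra which are $\varepsilon$-close on the generators are $\kappa$-close on all of $G$. Extend the images of the generators under $\sigma$ to a sequence of unitaries generating $\M$. Its law $\mu_0$ is a trace on the free group of countable rank.

The Jung property gives an open neighborhood $\mathcal O$ of $\mu_0$ such that every sequence in $\U(\M)$ with law in $\mathcal O$ can be conjugated to within $\varepsilon$ of $\sigma$ on the generators of $G$. Otherwise a sequence of counterexamples would define an embedding $\M\to\M^\omega$ not equivalent to the diagonal one. The same conclusion passes to sequences in $\U(\M^\omega)$, and these realize every law. Thus, if $\mu\in\mathcal O$ takes the value $1$ on the relators of $G$, then
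\begin{equation} \label{E:pin}
|\mu(x)-\tau(\sigma(x))|\le\kappa\qquad\text{for all }x\in G.
\end{equation}

Choose a set $\mathcal K\ni\mu_0$ of such traces, defined by these relators and finitely many closed rational inequalities. By \eqref{E:pin}, for each $\ell$ at least one of the sets
$$\{\mu\in\mathcal K:\mu(z_\ell)=1\},\qquad\{\mu\in\mathcal K:\operatorname{Re}\mu(z_\ell)\le c\}$$
is empty. Each is cut out of a countable product of discs by a computable list of closed semialgebraic conditions. By compactness, if it is empty then finitely many of the conditions are inconsistent. Inconsistency of a finite list is decidable by Tarski's theorem.

Search the two lists in parallel, and report the first set found to be empty. This algorithm always halts. For $\ell\in A_0$ the first set contains $\mu_0$, and for $\ell\in A_1$ the second does. So the algorithm separates $A_0$ from $A_1$, a contradiction.
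\end{proof}

\begin{remark}
We have not decided whether some non-hyperfinite factor has the Jung property; Corollary \ref{T:ec} concerns embeddings of $\N$ into the ultrapower of a larger factor. By \cite{AK} and Theorem \ref{T:enf}, an example could be neither Connes embeddable nor locally universal.
\end{remark}

\end{document}
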